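\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\ga{\gamma}
\def\pa{\partial}
\def\les{\lesssim}
\def\om{\omega}
\def\ve{\varepsilon}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\bH{\mathbf{H}}
\def\bL{\mathbf{L}}
\def\Lb{\underline{L}}
\def\lb{\underline{\ell}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Scattering for defocusing semilinear wave equations\\ with short range powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study large solutions of the energy subcritical defocusing wave equation in $\R^{1+d}$, $d\geq 3$, without symmetry. For data in a weighted energy space, we prove scattering in $\dot H^s\times \dot H^{s-1}$, $\frac12\leq s<1$, for all $p>1+\frac{2}{d-1}$, and we show that this lower bound is sharp. Scattering in the energy space is obtained for $p>1+\frac{8}{2d-3+\sqrt{4d-3}}$. This contains the range $p>1+\frac4d$ conjectured by Yang, and in the same range generic finite energy data scatter. On the other hand, we show that the conjecture fails in the critical Sobolev space when $d=3$.
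\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of real valued solutions of
\begin{equation}\label{eq:NLW}
\Box\phi=-\pa_t^2\phi+\Delta\phi=|\phi|^{p-1}\phi,\qquad \phi(0,x)=\phi_0(x),\quad \pa_t\phi(0,x)=\phi_1(x)
\end{equation}
in $\R^{1+d}$, where $d\geq 3$ and $1<p<\frac{d+2}{d-2}$.

Finite energy solutions are global by the work of Ginibre--Velo \cite{GV85}, \cite{GV89}. Whether they approach free waves is much less understood. Along an outgoing light ray the effective potential $|\phi|^{p-1}$ of a free wave has size $t^{-(d-1)(p-1)/2}$. It is integrable precisely in the \emph{short range} case $p>1+\frac{2}{d-1}$, and this is the largest range in which one can hope for scattering (see Glassey \cite{Gl}).

The classical large data results of Strauss \cite{St}, Pecher \cite{Pe}, Ginibre--Velo \cite{GV87} and Hidano \cite{Hi} rest on the conformal identity. They require $p$ to be above, or slightly below, the conformal power $\frac{d+3}{d-1}$. Using the $r$-weighted estimates of Dafermos--Rodnianski \cite{DR}, Yang \cite{Y1} proved energy decay for all short range powers. He deduced a bound for $\phi$ in $L^{(d+1)(p-1)/2}_{t,x}$, and scattering in both the energy space and the critical Sobolev space, for
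\[
p>p(d)=\frac{1+\sqrt{d^2+4d-4}}{d-1}.
\]
He conjectured that the sharp condition is $p>1+\frac4d$. Wei--Yang \cite{WY} restated the conjecture for the critical Sobolev space. In dimension three, pointwise decay estimates give scattering in the energy space for $p>2.3542$, see \cite{Y2}. To our knowledge, $2.3542$ for $d=3$ and $p(d)$ for $d\geq4$ are the lowest thresholds available for large data.

In another direction, Shen \cite{Sh1} weakened the decay required of the data when $d=3$, $3\leq p<5$, and Li--Shen \cite{LS} treated radial data for some subconformal powers. For data that merely have finite energy, Shen \cite{Sh2} proved scattering outside light cones when $3\leq d\leq5$ and $p>1+\frac6d$.

Our purpose is to reach the whole short range, and to examine the conjectured exponent $1+\frac4d$. It turns out that the answer depends on the norm.

\subsection{Statement of the main results}

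We only consider $t\geq0$, since the equation is time reversible. Write $r=|x|$, $\om=x/r$, $\jb{y}=(1+y^2)^{1/2}$ and
\[
\phi[t]=(\phi(t),\pa_t\phi(t)),\qquad \bH^s=\dot H^s\times\dot H^{s-1},\qquad X=(\dot H^1\cap L^{p+1})\times L^2 .
\]
The free propagator $\bL(t)$ is an isometry of each $\bH^s$. We say that $\phi$ \emph{scatters in $\bH^s$ to $z_+\in\bH^s$} if $\|\phi[t]-\bL(t)z_+\|_{\bH^s}\to0$. The critical index is $s_p=\frac d2-\frac2{p-1}$. As in \cite{Y1}, the data are measured by
\[
\E_{\ga}[\phi]=\int_{\R^d}(1+|x|)^{\ga}\Big(|\nabla\phi_0|^2+|\phi_1|^2+\frac{2}{p+1}|\phi_0|^{p+1}\Big)dx .
\]
Finally set
\[
a=\frac{(d-1)(p-1)}{2},\qquad \kappa=\frac{4}{p-1}-d+1,\qquad \ga_*=1+\frac{\kappa}{2+\kappa},\qquad p_0(d)=1+\frac{8}{2d-3+\sqrt{4d-3}} .
\]
The short range is $a>1$. When $p\leq\frac{d+3}{d-1}$ we have $\kappa\geq0$ and $1\leq\ga_*<2$. In this case
\[
\ga_*<a\iff (d-1)(2-a)^2<2a(a-1)\iff p>p_0(d).
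\]

\begin{Thm}\label{thm:main}
Let $1+\frac{2}{d-1}<p<\frac{d+2}{d-2}$ and $1<\ga_0<\min\{2,a\}$. Let $\phi$ solve \eqref{eq:NLW} with data in $X$ such that $\E_{\ga_0}[\phi]<\infty$. Then there is $z_+\in \bH^1$ with the following properties.
\begin{itemize}
\item For every $1-\frac{\ga_0}{2}<s<1$, we have $z_+\in\bH^s$ and
\begin{equation}\label{eq:main:s}
\|\phi[t]-\bL(t)z_+\|_{\bH^s}\leq C\,\E_{\ga_0}[\phi]^{\frac12}\jb{t}^{-\sigma},
\end{equation}
where $C$ and $\sigma>0$ depend only on $d$, $p$, $\ga_0$ and $s$.
\item If $p_0(d)<p\leq\frac{d+3}{d-1}$ and $\ga_0>\ga_*$, then
\begin{equation}\label{eq:main:1}
\|\phi[t]-\bL(t)z_+\|_{\bH^1}\leq C\jb{t}^{-\frac{2(\ga_0-\ga_*)}{d+1}},
\end{equation}
where $C$ depends only on $d$, $p$, $\ga_0$ and an upper bound for $\E_{\ga_0}[\phi]$.
\end{itemize}
\end{Thm}

For $p>\frac{d+3}{d-1}$, scattering in $\bH^1$ holds for every $\ga_0>1$ by \cite[Theorem 1.1]{Y1}. Our second theorem uses no weight.

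\begin{Thm}\label{thm:finite}
Let $1+\frac{2}{d-1}<p<\frac{d+2}{d-2}$.
\begin{itemize}
\item For every $z=(\phi_0,\phi_1)\in X$, the weak limit $Sz=\lim_{t\to\infty}\bL(-t)\phi[t]$ exists in $\bH^1$.
\item For every $z_+\in\bH^1$ there is a finite energy solution which scatters in $\bH^1$ to $z_+$.
\item If $p>p_0(d)$, there is a dense $G_\delta$ subset of $X$ such that all solutions with data in this set scatter in $\bH^1$.
\end{itemize}
\end{Thm}

The last theorem gives the obstructions.

\begin{Thm}\label{thm:no}
Let $\phi$ denote a finite energy solution of \eqref{eq:NLW}.
\begin{itemize}
\item If $1<p\leq1+\frac2{d-1}$, then $\phi$ does not scatter to a nonzero state in $\bH^s$ for any $0\leq s\leq 1$.
\item If $p_0(d)<p\leq1+\frac{4d}{d^2-1}$, then $\|\phi\|_{L^{(d+1)(p-1)/2}_{t,x}}=\infty$ for all nonzero data in $C_c^\infty$.
\item Let $d=3$. There is $p_1\in(\frac73,1+\sqrt2)$ such that for every $p_1<p<1+\sqrt2$ there are radial data in $C_c^\infty$ and $c>0$ with
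\begin{equation}\label{eq:lower}
|\phi(t,x)|\geq c\,t^{-\frac{2}{p-1}}\qquad\text{for } |x|\leq t/2 \text{ and all large } t .
\end{equation}
This solution does not scatter in $\bH^{s_p}$.
\end{itemize}
\end{Thm}

Some comments are in order.

\begin{remark}
Estimate \eqref{eq:main:s} always covers $\frac12\leq s<1$. The lower bound on $p$ is sharp by Theorem \ref{thm:no}. The lower bound on $s$ is sharp up to the endpoint, because data with finite $\E_{\ga_0}$ need not lie in $\bH^s$ for $s<1-\frac{\ga_0}2$. The hypothesis $\ga_0>1+\kappa$ of \cite{Y1} says exactly that $s_p>1-\frac{\ga_0}{2}$. So Theorem \ref{thm:main} contains the subconformal scattering result of that paper, and adds a rate.
\end{remark}

\begin{remark}
We have $p_0(3)=\frac73=1+\frac43$ and $p_0(d)<1+\frac4d$ for $d\geq4$. For example $p_0(4)\approx1.93$ and $p_0(5)\approx1.72$, whereas $p(4)\approx2.10$ and $p(5)\approx1.85$. Hence in the energy space scattering holds in the whole conjectured range, and the exponent $1+\frac4d$ is not sharp when $d\geq4$. By Theorem \ref{thm:no}, the spacetime bound cannot be extended to this range in any dimension, and the conjecture is false in the critical Sobolev space when $d=3$.
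\end{remark}

\begin{remark}
The formula for $p_0(d)$ gives $2\sqrt5-1$ at $d=2$, which is the exponent found in that dimension by Wei--Yang \cite{WY}. For $d=3$ we have $\ga_*=\frac{5-p}{2}$, which is the weight used by Shen \cite{Sh1} for $3<p<5$.
\end{remark}

\begin{remark}
We do not prove the endpoint $s=1$ of \eqref{eq:main:s} when $1+\frac{2}{d-1}<p\leq p_0(d)$. For these powers we do not exclude that some energy escapes to infinite frequency. We do not even show that $z_+\neq0$ for all nonzero data, although by \eqref{eq:tail} below this holds for small multiples of any nonzero data. We also leave open whether all finite energy data scatter in $\bH^1$, and the exact threshold in $\bH^{s_p}$.
\end{remark}

The proof of \eqref{eq:main:s} avoids estimating the nonlinearity in a Strichartz space. We compare $\phi$ with the free wave that has the same data at a large time $T$. Both obey the same $r$-weighted estimates, so both are nearly constant along outgoing rays after multiplication by $r^{(d-1)/2}$. This is in the spirit of the argument of Tsutsumi--Yajima \cite{TY} for the Schr\"odinger equation. For \eqref{eq:main:1} we cut the nonlinearity at a time dependent height and put the two pieces in different dual Strichartz spaces. The second statement of Theorem \ref{thm:finite} adapts the compactness method of Nakanishi \cite{Na}, and the third follows from a semicontinuity argument. The example \eqref{eq:lower} is driven by the same tail which causes blow up below $1+\sqrt2$ for the equation studied by John \cite{Jo}.

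Section 2 collects standard facts and two multiplier inequalities, and Section 3 derives the weighted energy estimates. Theorem \ref{thm:main} is proved in Sections 4 and 5, Theorem \ref{thm:finite} in Section 6 and Theorem \ref{thm:no} in Section 7.

\section{Preliminaries and energy method}

Let $f(y)=|y|^{p-1}y$, $L=\pa_t+\pa_r$, $\Lb=\pa_t-\pa_r$ and
\[
Z(t)=\bL(-t)\phi[t].
\]
Unless stated otherwise, the constants in $\les$ depend only on $d$, $p$ and the exponents $\ga_0$, $\ga$, $s$.

We use the following results of \cite{GV85}, \cite{GV89}, which extend from $H^1\times L^2$ to $X$ by finite speed of propagation. Every $z\in X$ gives a global solution $\phi[\cdot]\in C(\R;X)$, which is unique among weak solutions with bounded energy. It conserves $\E_0$ and lies locally in the Strichartz spaces of the energy level. In particular $|\phi|^{p-1}\in L^{(d+1)/2}_{loc}(\R^{1+d})$. Uniqueness and Rellich's theorem imply
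\begin{equation}\label{eq:weak}
z_n\rightharpoonup z\ \text{ in } X\quad\Longrightarrow\quad \phi_n[t]\rightharpoonup\phi[t]\ \text{ in } X\ \text{ for every } t.
\end{equation}

Let $q=\frac{2(d+1)}{d-1}$, so that $\frac1{q'}=\frac1q+\frac2{d+1}$. If $\Box w=F_1+F_2$ on an interval $I\ni t_0$, the Strichartz estimates \cite{GV95} give
\begin{align}
\|w[\cdot]\|_{L^\infty_t\bH^{1/2}}+\||\nabla|^{-1}\pa w\|_{L^q_{t,x}}&\les\|w[t_0]\|_{\bH^{1/2}}+\|F_1+F_2\|_{L^{q'}_{t,x}},\label{eq:Str0}\\
\|w[\cdot]\|_{L^\infty_t\bH^1}+\|w\|_{L^q_t\dot B^{1/2}_{q,2}}&\les\|w[t_0]\|_{\bH^1}+\|F_1\|_{L^1_tL^2_x}+\|F_2\|_{L^{q'}_t\dot B^{1/2}_{q',2}},\label{eq:Str}
\end{align}
where $\pa=(\pa_t,\nabla)$. We use the norm
\[
\|w\|_{\dot B^{1/2}_{b,2}}^2=\int_{\R^d}\|w(\cdot+y)-w\|_{L^b}^2\,\frac{dy}{|y|^{d+1}} .
\]

Data in $C_c^\infty$ are dense in the weighted energy spaces, by Hardy's inequality. In view of \eqref{eq:weak} and weak lower semicontinuity, it suffices to prove our a priori bounds for such data. \emph{Until the end of Section 5 the data are therefore smooth and compactly supported.} Applying \eqref{eq:Str0} on short time intervals to the spatial difference quotients of $\phi$, we get
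\begin{equation}\label{eq:reg}
\phi,\ \pa\phi\in L^q_{loc}(\R^{1+d}),\qquad f(\phi)\in L^{q'}_{loc}(\R^{1+d}).
\end{equation}

For $0<T\leq\infty$, let $\phi^T$ be equal to $\phi$ for $t\leq T$, and to the free wave with data $\phi[T]$ for $t\geq T$. Thus $\phi^\infty=\phi$. The function $\psi=r^{\frac{d-1}2}\phi^T$ solves
\begin{equation}\label{eq:psi}
\Lb L\psi=r^{-2}(\Delta_\om-c_d)\psi-1_{\{t<T\}}r^{-a}f(\psi),\qquad c_d=\frac{(d-1)(d-3)}4\geq0 .
\end{equation}
Define the following functions of $(t,r)$, all integrals being over the unit sphere:
\begin{gather*}
\ell=\int|L\psi|^2d\om,\qquad \lb=\int|\Lb\psi|^2d\om,\\
g=r^{-2}\int\big(|\nabla_\om\psi|^2+c_d\psi^2\big)d\om,\qquad h=1_{\{t<T\}}\frac{2r^{-a}}{p+1}\int|\psi|^{p+1}d\om .
\end{gather*}
Note that $\int_0^\infty h\,dr=\frac2{p+1}\int|\phi|^{p+1}dx$ for $t<T$. For $w\in\dot H^1$ and $\psi_w=r^{\frac{d-1}2}w$, integration by parts gives
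\begin{equation}\label{eq:H1}
\|\nabla w\|_{L^2}^2=\iint |\pa_r\psi_w|^2+r^{-2}\big(|\nabla_\om\psi_w|^2+c_d\psi_w^2\big)\,drd\om .
\end{equation}

\begin{Lem}\label{lem:mult}
Let $\ga\geq1$ and let $k=k(t-r)\geq0$ be locally Lipschitz. Then, in the sense of distributions in $t$,
\begin{gather}
\frac{d}{dt}\int_0^\infty kr^\ga(\ell+g+h)dr+\int_0^\infty kr^{\ga-1}\big(\ga\ell+(2-\ga)g+(a-\ga)h\big)dr\leq2\int_0^\infty k'r^\ga\ell\,dr,\label{eq:rp}\\
\frac{d}{dt}\int_0^\infty k(\ell+\lb+2g+2h)dr\leq2\int_0^\infty k'(\ell+g+h)dr .\label{eq:en}
\end{gather}
\end{Lem}

\begin{proof}
Multiply \eqref{eq:psi} by $2L\psi$ or by $2\Lb\psi$, and integrate over the sphere. For $t\neq T$ this gives
\[
\Lb\ell+L(g+h)+\frac{2g+ah}{r}=0,\qquad L\lb+\Lb(g+h)-\frac{2g+ah}{r}=0 .
\]
We have $Lk=0$ and $\Lb k=2k'$. Multiply the first identity by $kr^\ga$ and the sum of the two by $k$, and integrate in $r$. This yields \eqref{eq:rp} and \eqref{eq:en} with equality. There is no contribution from $r=0$, since for smooth functions $\ell$, $g$, $h$ are bounded near $r=0$ and $\ell-\lb=O(r)$. At $t=T$ the term $h\geq 0$ is dropped, which produces a downward jump.

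To justify the computation, carry out its linear part for a spatial mollification of $\phi^T$. By \eqref{eq:reg}, the terms containing $f(\phi)\pa\phi$ and $f(\phi)\phi$ converge in $L^1_{loc}$ as the mollification is removed.
\end{proof}

Take $k(y)=\frac\pi2-\arctan y$ in \eqref{eq:en}. We obtain the flux bound
\begin{equation}\label{eq:flux}
\int_0^\infty\int_{\R^d}\jb{t-r}^{-2}|\phi|^{p+1}dxdt\les\E_0[\phi].
\end{equation}
By approximation it holds for all data in $X$ and all $1<p<\frac{d+2}{d-2}$.

\section{The weighted energy estimates}

In Sections 3--5 we assume $1<\ga<\ga_0<\min\{2,a\}$ and write $M=\E_{\ga_0}[\phi]^{1/2}$. For $b\geq0$ let
\[
Q_b(t)=\int_0^\infty r^b(\ell+g+h)dr .
\]
The next proposition is a version of the estimates of \cite{Y1} on time slices, and its proof is the argument of \cite{DR}. What we need in addition is the uniformity in $T$.

\begin{Prop}\label{prop:w}
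Uniformly in $0<T\leq\infty$, $t\geq0$ and $R\geq1$, we have
\begin{gather}
Q_{\ga_0}(t)\les M^2,\qquad \int_0^\infty\int_{|\tau-r|\leq2R}r^{\ga_0}\ell(\tau,r)\,drd\tau\les RM^2,\label{eq:w1}\\
\int_t^\infty Q_0(\tau)d\tau\les\jb{t}^{1-\ga_0}M^2,\label{eq:w2}\\
\int_0^\infty\jb{t-r}^{\ga}(\ell+\lb+g)dr+\int_{\R^d}\jb{t-r}^{\ga-2}|\phi^T(t,x)|^2dx\les M^2 .\label{eq:w3}
\end{gather}
\end{Prop}

\begin{proof}
By Hardy's inequality, $\int(1+r)^{\ga_0}(\ell+\lb+g+h)dr\les M^2$ at $t=0$. Use \eqref{eq:rp} with $k=1$ and exponent $b\in\{1,\ga_0\}$. The coefficients $b$, $2-b$ and $a-b$ are positive, so for some $c>0$
\begin{equation}\label{eq:mono}
Q_b(t_2)+c\int_{t_1}^{t_2}Q_{b-1}(\tau)d\tau\leq Q_b(t_1)\les M^2,\qquad 0\leq t_1\leq t_2 .
\end{equation}
This contains the first bound in \eqref{eq:w1}. The second follows from \eqref{eq:rp} with exponent $\ga_0$ and $k(y)=\min\{4R,\max\{2R-y,0\}\}$.

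For all $r,t>0$ we have $r\leq t^{1-\ga_0}r^{\ga_0}+t^{2-\ga_0}r^{\ga_0-1}$. Since $Q_1$ is nonincreasing,
\[
Q_1(t)\leq\frac2t\int_{t/2}^tQ_1(\tau)d\tau\leq t^{1-\ga_0}\Big(\sup_\tau Q_{\ga_0}(\tau)+2\int_0^\infty Q_{\ga_0-1}(\tau)d\tau\Big)\les t^{1-\ga_0}M^2 .
\]
Now \eqref{eq:mono} with $b=1$ gives \eqref{eq:w2}.

Next take $k(y)=\jb{y}^\ga$ in \eqref{eq:en}. Since $k'(t-r)\leq\ga\jb{t}^{\ga-1}$ for $r\geq0$, the first integral in \eqref{eq:w3} is bounded by a multiple of
\[
M^2+\int_0^\infty\jb{\tau}^{\ga-1}Q_0(\tau)d\tau\les M^2 .
\]
Here we used \eqref{eq:w2} on dyadic intervals and $\ga<\ga_0$.

For the second integral, let $n(y)=\int_0^y\jb{y'}^{\ga-2}dy'$. Then $|n(y)|\les\jb{y}^{\ga-1}$ because $\ga>1$. For compactly supported $\xi\in H^1(\R)$, the identity $\int n'\xi^2=-2\int n\xi\xi'$ therefore gives
\[
\int\jb{y}^{\ga-2}\xi^2dy\les\int\jb{y}^\ga|\xi'|^2dy .
\]
Apply this on each ray to $\xi(y)=\psi(t,t-y,\om)$, which vanishes at $r=0$ and is extended by zero to $r<0$.
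\end{proof}

\section{Scattering for all short range powers}

Let $P_\lambda$ be the Fourier projection onto frequencies of size at most $\lambda$. Fix $\chi\in C_c^\infty(-2,2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$, and put $\chi_R=\chi(\frac{t-r}R)$. The following lemma reduces the $\bH^1$ norm at bounded frequencies to an $L^2$ norm near the light cone.

\begin{Lem}\label{lem:split}
Let $w=\phi$ or $w=\phi-\phi^T$. Then
\begin{align}
\|P_\lambda w[t]\|_{\bH^1}&\les\lambda\|\chi_Rw(t)\|_{L^2}+MR^{-\ga/2},&&1\leq R\leq t/4,\quad\lambda>0,\label{eq:split}\\
\|P_\lambda w[t]\|_{\bH^1}&\les M\lambda^{\ga/2},&&t\geq0,\quad 0<\lambda\leq1.\label{eq:low}
\end{align}
\end{Lem}

\begin{proof}
By the triangle inequality, $w$ satisfies the parts of \eqref{eq:w1} and \eqref{eq:w3} that do not involve $h$. Hence for all $t\geq0$ and $R\geq1$,
\begin{equation}\label{eq:near}
\|w(t)\|_{L^2(|t-r|\leq2R)}\les MR^{1-\ga/2}.
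\end{equation}
Together with \eqref{eq:H1} and \eqref{eq:w3}, this gives $\|\nabla((1-\chi_R)w)\|_{L^2}\les MR^{-\ga/2}$. So $P_\lambda\nabla w$ obeys \eqref{eq:split} for all $R\geq1$. Taking $R=\lambda^{-1}$ and using \eqref{eq:near}, we see that it also obeys \eqref{eq:low}.

For the time derivative, let $1\leq R\leq t/4$. Then $r\geq t/2\geq2R$ on the support of $\chi_R$. Write
\[
\pa_tw=-\operatorname{div}(\om\chi_Rw)+w_1,\qquad w_1=(1-\chi_R)\pa_tw+\chi_Rr^{-\frac{d-1}2}L\psi_w+\Big(\pa_r\chi_R+\frac{d-1}{2r}\chi_R\Big)w .
\]
Each of the three terms of $w_1$ has $L^2$ norm $\les MR^{-\ga/2}$, by \eqref{eq:w3}, \eqref{eq:w1} and \eqref{eq:near} respectively. This proves \eqref{eq:split}, and also \eqref{eq:low} when $\lambda\geq4/t$.

If $t\geq4$ and $\lambda<4/t$, take $R=t/4$. We have $r\leq5|t-r|$ on the support of $1-\chi_R$, and $r\leq2t$ on the support of $\chi_R$. Hence $\|r^{\ga/2}w_1\|_{L^2}\les M$. The dual form of Hardy's inequality gives
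\[
\|P_\lambda w_1\|_{L^2}\leq\lambda^{\ga/2}\|w_1\|_{\dot H^{-\ga/2}}\les\lambda^{\ga/2}\|r^{\ga/2}w_1\|_{L^2}\les M\lambda^{\ga/2}.
\]
The divergence term contributes $\les\lambda Mt^{1-\ga/2}\les M\lambda^{\ga/2}$. Finally, if $t\leq4$, then $\|r^{\ga/2}\pa_tw\|_{L^2}\les M$ by \eqref{eq:w3}, and the same inequality applies to $\pa_tw$ itself.
\end{proof}

We now prove \eqref{eq:main:s}. Given $s$, choose $\ga\in(1,\ga_0)$ with $s>1-\frac\ga2$. Summing \eqref{eq:low} over dyadic frequencies gives
\begin{equation}\label{eq:lows}
\|P_\lambda w[t]\|_{\bH^s}\les M\lambda^{s-1+\ga/2},\qquad 0<\lambda\leq1 .
\end{equation}
With energy conservation, this shows that $\|Z(t)\|_{\bH^s}\les M$ for all $t\geq0$.

Let $t\geq T\geq8$, $1\leq R\leq T/4$ and $w=\phi-\phi^T$. Since $w(T)=0$, for $|y|\leq2R$ we have
\[
\psi_w(t,t-y,\om)=\int_T^t(L\psi_w)(\tau,\tau-y,\om)\,d\tau .
\]
Along this ray $r\geq\tau/2$. By the Cauchy--Schwarz inequality and the second bound in \eqref{eq:w1},
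\[
\|\chi_Rw(t)\|_{L^2}^2\les RM^2\int_T^\infty\tau^{-\ga_0}d\tau\les M^2RT^{1-\ga}.
\]
Put $\nu=\frac{\ga-1}4<\frac14$ and $\Lambda=R=T^\nu$. Then $R\leq T/4$, and \eqref{eq:split} yields
\[
\|P_\Lambda w[t]\|_{\bH^1}\les M\big(T^{\frac32\nu-2\nu}+T^{-\nu\ga/2}\big)\les MT^{-\nu/2}.
\]
Let $\lambda=T^{-\nu/\ga}$. We use \eqref{eq:lows} for frequencies below $\lambda$, the last estimate for frequencies between $\lambda$ and $\Lambda$, and the energy for frequencies above $\Lambda$. The result is
\[
\|Z(t)-Z(T)\|_{\bH^s}=\|w[t]\|_{\bH^s}\les M\big(\lambda^{s-1+\ga/2}+\lambda^{s-1}T^{-\nu/2}+\Lambda^{s-1}\big)\les MT^{-\sigma},
\]
where $\sigma=\nu\min\{1-s,\ (s-1+\frac\ga2)/\ga\}>0$.

This bound and the bound for $\|Z(t)\|_{\bH^s}$ pass to general data. Therefore $Z(t)$ converges in $\bH^s$ at the stated rate. The limit $z_+$ does not depend on $s$, and it lies in $\bH^1$ by energy conservation. This proves the first part of Theorem \ref{thm:main}.

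\section{Scattering in the energy space}

Assume that $\kappa\geq0$ and $\mu=\ga_0-\ga_*>0$. Let $T\geq1$ and $I=[T,2T]$. All spacetime norms in this section are taken over $I\times\R^d$. By \eqref{eq:w2},
\begin{equation}\label{eq:pot}
\int_I\int_{\R^d}|\phi|^{p+1}dxdt\les M^2T^{1-\ga_0}.
\end{equation}
Define the height $A>0$ by $A^{p-1}=T^{-\frac2{2+\kappa}}$ and split
\[
f=f_1+f_2,\qquad f_1(y)=\min\{|y|,A\}^p\operatorname{sgn}y .
\]
Since $f_1(y)^2\leq A^{p-1}|y|^{p+1}$, estimate \eqref{eq:pot} gives
\begin{equation}\label{eq:f1}
\|f_1(\phi)\|_{L^1_tL^2_x}^2\les T\cdot A^{p-1}\cdot M^2T^{1-\ga_0}=M^2T^{-\mu}.
\end{equation}

Let $V(y)=|y|^{p-1}1_{\{|y|>A\}}$. We have $p+1-\frac{(d+1)(p-1)}2=\frac{\kappa(p-1)}2\geq0$, so \eqref{eq:pot} also gives
\begin{equation}\label{eq:V}
\|V(\phi)\|_{L^{(d+1)/2}_{t,x}}^{(d+1)/2}\les A^{-\frac{\kappa(p-1)}2}M^2T^{1-\ga_0}=M^2T^{-\mu}.
\end{equation}
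Now $f_2'=pV$ almost everywhere, and $V$ is nondecreasing in $|y|$. Hence
\[
|f_2(y_1)-f_2(y_2)|\leq p\big(V(y_1)+V(y_2)\big)|y_1-y_2| .
\]
Set $Y=\|\phi\|_{L^q_t\dot B^{1/2}_{q,2}}$, which is finite by \eqref{eq:reg}. H\"older's inequality, first in $x$ and then in $t$, shows that
\begin{equation}\label{eq:f2}
\|f_2(\phi)\|_{L^{q'}_t\dot B^{1/2}_{q',2}}\les\|V(\phi)\|_{L^{(d+1)/2}_{t,x}}Y\les(M^2T^{-\mu})^{\frac2{d+1}}Y .
\end{equation}

Inserting \eqref{eq:f1} and \eqref{eq:f2} into \eqref{eq:Str}, we find
\[
Y\les M+(M^2T^{-\mu})^{\frac2{d+1}}Y .
\]
Thus $Y\les M$ for $T\geq T_0(M)$. Apply \eqref{eq:Str} once more, this time to $\phi-\phi^T$, which has zero data at time $T$. Since $\frac2{d+1}\leq\frac12$, we get
\[
\sup_{t\in I}\|Z(t)-Z(T)\|_{\bH^1}\leq C(M)\,T^{-\frac{2\mu}{d+1}},\qquad T\geq T_0(M).
\]
This bound passes to general data, and summation over dyadic intervals gives \eqref{eq:main:1} for $t\geq T_0(M)$. For smaller $t$, \eqref{eq:main:1} follows from energy conservation. The proof of Theorem \ref{thm:main} is complete.

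\section{Solutions with finite energy}

In this section we prove Theorem \ref{thm:finite}, so the data are arbitrary elements of $X$. Denote the inner product of $\bH^1$ by $(\cdot,\cdot)$. Let $\mathcal T$ be the dense subspace of real pairs whose Fourier transforms lie in $C_c^\infty(\R^d\setminus\{0\})$. For $\zeta\in\mathcal T$, define the free wave $\eta$ by $\eta[t]=\bL(t)\zeta$. By stationary phase,
\begin{equation}\label{eq:sp}
|\eta|+|\pa_t\eta|+|\Delta\eta|\leq C_{\zeta,N}\jb{t}^{-\frac{d-1}2}\jb{t-r}^{-N},\qquad t\geq0,\quad N\geq 0.
\end{equation}

\emph{Existence of the weak limit.} The equation gives $\frac d{dt}(Z(t),\zeta)=-\int f(\phi)\pa_t\eta\,dx$. By H\"older's inequality, \eqref{eq:flux} and \eqref{eq:sp}, for $0\leq t_1\leq t_2$ we have
\begin{equation}\label{eq:tail}
\begin{split}
|(Z(t_2)-Z(t_1),\zeta)|&\les\E_0[\phi]^{\frac p{p+1}}\Big(\int_{t_1}^\infty\!\!\int\jb{t-r}^{2p}|\pa_t\eta|^{p+1}dxdt\Big)^{\frac1{p+1}}\\
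&\leq C_\zeta\,\E_0[\phi]^{\frac p{p+1}}\jb{t_1}^{\frac{1-a}{p+1}}.
\end{split}
\end{equation}
(For radial solutions, the flux is used in the same way in \cite{LS}.) Since $a>1$ and $Z(t)$ is bounded in $\bH^1$, the weak limit $Sz$ exists.

Define the energy defect
\[
D(z)=\E_0[\phi]-\|Sz\|_{\bH^1}^2\geq0 .
\]
Expanding the square and using $\|Z(t)\|^2_{\bH^1}\leq\E_0[\phi]$, we obtain
\begin{equation}\label{eq:D}
\limsup_{t\to\infty}\|Z(t)-Sz\|_{\bH^1}^2\leq D(z).
\end{equation}
So the solution scatters in $\bH^1$ whenever $D(z)=0$.

\emph{Prescribed scattering states.} Given $z_+\in\bH^1$, choose $\zeta_n\in\mathcal T$ converging to $z_+$. By \eqref{eq:sp}, there are times $T_n\geq n$ such that the first component of $\bL(T_n)\zeta_n$ has $L^{p+1}$ norm at most $1/n$. Let $\phi_n$ solve \eqref{eq:NLW} with $\phi_n[T_n]=\bL(T_n)\zeta_n$. Then $\E_0[\phi_n]\to\|z_+\|_{\bH^1}^2$. Along a subsequence $\phi_n[0]\rightharpoonup z$ in $X$, and the solution with data $z$ has energy at most $\|z_+\|_{\bH^1}^2$.

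Apply \eqref{eq:tail} to $\phi_n$ with $t_2=T_n$. Let $n\to\infty$ using \eqref{eq:weak}, and then let $t_1\to\infty$. This gives $Sz=z_+$, and hence $D(z)=0$.

\emph{Generic scattering.} By \eqref{eq:weak} and \eqref{eq:tail}, the function $z\mapsto(Sz,\zeta)$ is a locally uniform limit of continuous functions on $X$. It is therefore continuous. Taking the supremum over unit vectors $\zeta\in\mathcal T$, we see that $\|Sz\|_{\bH^1}$ is lower semicontinuous. So $D$ is upper semicontinuous, and
\[
\{D=0\}=\bigcap_{n\geq1}\{D<1/n\}
\]
is a $G_\delta$ set.

Suppose that $p>p_0(d)$ and that the data are in $C_c^\infty$. Then $Z(t)$ converges strongly in $\bH^1$, by Theorem \ref{thm:main} if $p\leq\frac{d+3}{d-1}$ and by \cite[Theorem 1.1]{Y1} otherwise. By \eqref{eq:w2}, the potential energy tends to zero along a sequence of times. Hence $D=0$ for all such data. Since they are dense in $X$, Theorem \ref{thm:finite} follows from \eqref{eq:D}.

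\section{Obstructions to scattering}

\subsection{Long range powers and the spacetime bound}

As in \cite{Gl}, we test the solution against a free wave.

\begin{Lem}\label{lem:no}
Let $\phi$ be a finite energy solution such that
\[
\int_0^\infty\int_{\R^d}\jb{t-r}^{-2}|\phi|^{b}dxdt<\infty\qquad\text{for some } 1<b\leq\frac{2d}{d-1}.
\]
If $\zeta\in\mathcal T$ and $(Z(t),\zeta)$ has a limit as $t\to\infty$, then this limit is zero.
\end{Lem}

\begin{proof}
Since $\pa_t^2\eta=\Delta\eta$, we have
\[
(Z(t),\zeta)=\frac d{dt}\int\phi\,\pa_t\eta\,dx-2\int\phi\,\Delta\eta\,dx .
\]
Fix $\beta\in C_c^\infty(1,2)$ with $\int\beta=1$. Integrating by parts in $t$ and using \eqref{eq:sp} and H\"older's inequality, we get for $T\geq1$
\begin{align*}
\Big|\frac1T\int\beta\Big(\frac tT\Big)(Z(t),\zeta)dt\Big|&\leq\frac CT\int_T^{2T}\!\!\int|\phi|\big(|\pa_t\eta|+|\Delta\eta|\big)dxdt\\
&\leq C_\zeta T^{\frac{d-1}2-\frac db}\Big(\int_T^{2T}\!\!\int\jb{t-r}^{-2}|\phi|^bdxdt\Big)^{\frac1b}.
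\end{align*}
The power of $T$ is nonpositive and the last factor tends to zero.
\end{proof}

If $p\leq1+\frac2{d-1}$, then $p+1\leq\frac{2d}{d-1}$. By \eqref{eq:flux} the lemma applies with $b=p+1$, which proves the first statement of Theorem \ref{thm:no}.

If $p_0(d)<p\leq1+\frac{4d}{d^2-1}$, then $b=\frac{(d+1)(p-1)}2$ lies in $(1,\frac{2d}{d-1}]$. So $\phi\in L^b_{t,x}$ would force $Sz=0$. But we saw in Section 6 that $\|Sz\|_{\bH^1}^2=\E_0[\phi]$ for data in $C_c^\infty$. This proves the second statement.

\subsection{The critical Sobolev space}

Let $d=3$, so that $a=p-1$. Assume $\frac75\leq a<\sqrt2$ and put $\ve=2-a^2>0$. Note that $p(1-a)=\ve-1$. We shall choose first $\ve$ small, then $U\geq2$ large, and then $\delta>0$ small. In this subsection $C$ and the constants in $\les$ and $\simeq$ are independent of $\ve$, $U$ and $\delta$, while $C_U$ may depend on $U$. Here $A\simeq B$ means $A\les B\les A$.

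Fix a nonzero even function $\rho\geq0$ in $C_c^\infty(-1,1)$, and take
\[
\phi_0=0,\qquad\phi_1=-\delta\,r^{-1}\rho'(r/2).
\]
These data are smooth, and the solution is radial and of class $C^2$ by \cite{Jor}. Let $u=\frac{t-r}2$ and $v=\frac{t+r}2$, so that $r=v-u$. The function $\psi=r\phi$ satisfies $\pa_u\pa_v\psi=-r^{-a}f(\psi)$. It vanishes for $u\leq-1$ and for $v=|u|$. Therefore
\begin{equation}\label{eq:int}
\psi(u,v)=\delta\big(\rho(u)-\rho(v)\big)-\int_{|u|}^vJ(u,v')dv',\qquad J(u,v)=\int_{-v}^u(v-u')^{-a}f(\psi(u',v))du' .
\end{equation}
By \eqref{eq:H1} and the support property, $\psi$ is bounded on each region $\{u\leq u_1\}$. Hence $\psi=O(\min\{1,r\})$ and $J=O(\jb{v}^{-a})$ there. It follows that $\Psi(u)=\lim_{v\to\infty}\psi(u,v)$ exists locally uniformly. Put
\[
m(u)=\int_{-1}^uf(\Psi(u'))du',\qquad K(u,v)=\Big(1-\frac uv\Big)^{-a}f(\psi(u,v))-f(\Psi(u)).
\]
For $v\geq u\geq U$ we then have
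\begin{equation}\label{eq:K}
v^aJ(u,v)-m(u)=\int_{-1}^uK(u',v)du' .
\end{equation}
This expression is continuous, and it tends to zero as $v\to\infty$, locally uniformly in $u$. So
\[
e(u)=\sup_{v\geq u}|v^aJ(u,v)-m(u)|
\]
is continuous on $[U,\infty)$. Our aim is to show that $m>0$ and $e\leq m/2$ on this interval.

\emph{Step 1: the region $u\leq U$.} Let $N(\tau)$ be the supremum of $|\psi|/\min\{1,r\}$ over $\{u\leq U,\ t\leq\tau\}$. In this set $|J|\leq C_UN^p\jb{v}^{-a}$, so \eqref{eq:int} gives $N\leq C\delta+C_UN^p$. Since $N$ is continuous and $N(0)=0$, we have $N\les\delta$ for small $\delta$. Thus for $u\leq U$,
\[
\big|\psi-\delta(\rho(u)-\rho(v))\big|\leq C_U\delta^p\min\{1,r\},\qquad |\psi-\Psi|\leq C_U\delta^pv^{1-a}\quad(v\geq1).
\]
In particular $m(U)\simeq\delta^p$ if $\delta$ is small.

Let $v\geq U$. For $|u'|\leq1$, the bounds above give $|K(u',v)|\leq C\delta^pv^{-1}+C_U\delta^{p+a}v^{1-a}$. For $1\leq u'<U$, they give $|K(u',v)|\leq C_U\delta^{p^2}v^{1-a}$, as one sees by treating $v\leq2U$ and $v\geq2U$ separately. Since $p^2\geq p+a$ and $a-1\geq\frac25$, we conclude that
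\begin{equation}\label{eq:K1}
\int_{-1}^U|K(u',v)|du'\les\big(U^{-1}+C_U\delta^a\big)\,m(U)\,(U/u)^{\frac25},\qquad v\geq u\geq U.
\end{equation}
In particular $e(U)\leq m(U)/4$ for large $U$ and small $\delta$. We also take $\delta$ so small that $m(U)^{-a}\geq U^\ve/\ve$.

\emph{Step 2: the bootstrap.} Suppose that $m>0$ and $e\leq m/2$ on $[U,u_*)$. For $u$ in this interval, $J(u,v)\simeq m(u)v^{-a}$, and \eqref{eq:int} gives
\begin{equation}\label{eq:prof}
-\psi(u,v)\simeq m(u)\big(u^{1-a}-v^{1-a}\big),\qquad -\Psi(u)\simeq m(u)u^{1-a},\qquad|\psi-\Psi|\les m(u)v^{1-a}.
\end{equation}
Hence $-m'=|\Psi|^p\simeq m^pu^{\ve-1}$, that is, $(m^{-a})'\simeq u^{\ve-1}$. Integration yields
\begin{equation}\label{eq:m}
m(u)^{-a}\simeq m(U)^{-a}+\frac{u^\ve-U^\ve}{\ve}\geq\frac{u^\ve}{\ve}.
\end{equation}
So $m$ stays bounded away from zero on bounded intervals, and $|m'|=|\Psi|^p\les\ve m/u$. If $\ve$ is small, it follows that
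\begin{equation}\label{eq:slow}
m(u')\leq(u/u')^{\frac15}m(u),\qquad U\leq u'\leq u<u_* .
\end{equation}

We claim that for $U\leq u'<u_*$ and $v>u'$,
\[
|K(u',v)|\les|\Psi(u')|^p(u'/v)^{a-1}.
\]
If $u'\geq v/2$, this holds because \eqref{eq:prof} implies $|\psi|\les|\Psi|(1-u'/v)$, and $p>a$. If $u'\leq v/2$, it follows from $|(1-u'/v)^{-a}-1|\les u'/v$ and $|\psi-\Psi|\les|\Psi|(u'/v)^{a-1}$.

Using the claim and \eqref{eq:slow}, we obtain for $v\geq u$
\[
\int_U^u|K(u',v)|du'\les\ve\int_U^um(u')\Big(\frac{u'}u\Big)^{\frac25}\frac{du'}{u'}\les\ve\,m(u).
\]
Combining this with \eqref{eq:K}, \eqref{eq:K1} and \eqref{eq:slow}, we find
\[
e(u)\les\big(\ve+U^{-1}+C_U\delta^a\big)m(u).
\]
With our choice of parameters this gives $e\leq m/4$ on $[U,u_*)$. By continuity, the bootstrap assumption holds on all of $[U,\infty)$.

\emph{Step 3: conclusion.} By \eqref{eq:m}, $m(u)\simeq\ve^{1/a}u^{-\ve/a}$ for large $u$. If $r\leq t/2$, then $u\simeq v\simeq t$. So for large $t$, \eqref{eq:prof} gives
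\[
-\phi(t,x)\simeq m(u)\,t^{-a}\simeq\ve^{\frac1a}\,t^{-\frac{\ve+a^2}{a}}=\ve^{\frac1a}\,t^{-\frac2{p-1}}.
\]
This is \eqref{eq:lower}. Consequently $\|\phi(t)\|_{L^b}$ stays bounded away from zero, where $b=\frac{3(p-1)}2>2$.

On the other hand, $\dot H^{s_p}(\R^3)\subset L^b(\R^3)$. By \eqref{eq:sp} and the density of $\mathcal T$, every free wave with data in $\bH^{s_p}$ tends to zero in $L^b$. Hence $\phi$ does not scatter in $\bH^{s_p}$, and Theorem \ref{thm:no} is proved.

\begin{thebibliography}{99}

\bibitem{DR} M. Dafermos and I. Rodnianski. A new physical-space approach to decay for the wave equation with applications to black hole spacetimes. In \emph{XVIth International Congress on Mathematical Physics}, 421--432. World Scientific, 2010.

\bibitem{GV85} J. Ginibre and G. Velo. The global Cauchy problem for the non linear Klein--Gordon equation. \emph{Math. Z.} 189 (1985), 487--505.

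\bibitem{GV87} J. Ginibre and G. Velo. Conformal invariance and time decay for non linear wave equations I, II. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 47 (1987), 221--276.

\bibitem{GV89} J. Ginibre and G. Velo. The global Cauchy problem for the non linear Klein--Gordon equation II. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 6 (1989), 15--35.

\bibitem{GV95} J. Ginibre and G. Velo. Generalized Strichartz inequalities for the wave equation. \emph{J. Funct. Anal.} 133 (1995), 50--68.

\bibitem{Gl} R. Glassey. On the asymptotic behavior of nonlinear wave equations. \emph{Trans. Amer. Math. Soc.} 182 (1973), 187--200.

\bibitem{Hi} K. Hidano. Conformal conservation law, time decay and scattering for nonlinear wave equations. \emph{J. Anal. Math.} 91 (2003), 269--295.

\bibitem{Jo} F. John. Blow-up of solutions of nonlinear wave equations in three space dimensions. \emph{Manuscripta Math.} 28 (1979), 235--268.

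\bibitem{Jor} K. J\"orgens. Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen. \emph{Math. Z.} 77 (1961), 295--308.

\bibitem{LS} L. Li and R. Shen. Energy distribution of solutions to defocusing semi-linear wave equation in higher dimensional space. arXiv:2106.13994.

\bibitem{Na} K. Nakanishi. Asymptotically-free solutions for the short-range nonlinear Schr\"odinger equation. \emph{SIAM J. Math. Anal.} 32 (2001), 1265--1271.

\bibitem{Pe} H. Pecher. Decay of solutions of nonlinear wave equations in three space dimensions. \emph{J. Funct. Anal.} 46 (1982), 221--229.

\bibitem{Sh1} R. Shen. Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation. arXiv:1910.09805.

\bibitem{Sh2} R. Shen. Exterior scattering of non-radial solutions to energy subcritical wave equations. arXiv:2009.13991.

\bibitem{St} W. Strauss. Decay and asymptotics for $\Box u=F(u)$. \emph{J. Funct. Anal.} 2 (1968), 409--457.

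\bibitem{TY} Y. Tsutsumi and K. Yajima. The asymptotic behavior of nonlinear Schr\"odinger equations. \emph{Bull. Amer. Math. Soc.} 11 (1984), 186--188.

\bibitem{WY} D. Wei and S. Yang. On the global behaviors for defocusing semilinear wave equations in $\R^{1+2}$. arXiv:2003.02399.

\bibitem{Y1} S. Yang. Global behaviors of defocusing semilinear wave equations. arXiv:1908.00606.

\bibitem{Y2} S. Yang. Pointwise decay for semilinear wave equations in $\R^{1+3}$. arXiv:1908.00607.

\end{thebibliography}

\end{document}
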